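# Boundary regularity for the Monge–Ampère equation with Neumann and Robin conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Caffarelli's $C^{1,\beta}$, $W^{2,p}$ and $C^{2,\alpha}$ estimates hold up to the boundary for the problem $\det D^2u=f$, $u_\nu=\varphi(x,u)$, on a uniformly convex domain in any dimension. If $f$ is measurable and $0<\lambda\le f\le\Lambda$, every weak solution is globally $C^{1,\beta}$ for all $\beta<\lambda/\Lambda$, and globally $W^{2,1+\varepsilon}$. It is $W^{2,p}$, $C^{1,1}$ or $C^{2,\alpha}$ when $f$ is continuous, Dini or Hölder, respectively. The only structural assumption is that $\varphi_u$ is less than the smallest principal curvature of the boundary, and this is sharp for $n\ge4$. As an application, we solve the capillary $L_p$ dual Minkowski problem for $p>q$ with nonsmooth data.

**Keywords:** Monge–Ampère equation, Neumann problem, Robin boundary condition, capillary hypersurfaces.

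**MSC 2020:** Primary 35J96, 35B65. Secondary 35J66, 52A20.

## 1. Introduction

Minkowski-type problems prescribe a measure, and its density need not be differentiable. This leads to the equation $\det D^2u=f$ with rough $f$. For strictly convex solutions, Caffarelli [C1, C2] proved interior $C^{1,\beta}$, $W^{2,p}$ and $C^{2,\alpha}$ estimates when $f$ lies between positive constants and is, respectively, measurable, continuous or Hölder. The interior $W^{2,1+\varepsilon}$ estimate is due to De Philippis, Figalli and Savin [DFS] and to Schmidt [Sc].

Boundary versions are known for two of the three classical boundary conditions. The Dirichlet problem was treated by Trudinger and Wang [TW] and by Savin [S1, S2]. The second boundary value problem was treated by Caffarelli [C3, C4], by Chen, Liu and Wang [CLW], and by Collins and Tong [CT]. This paper concerns the third.

### 1.1. The Neumann problem and capillary hypersurfaces

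Let $\Omega\subset\mathbb R^n$, $n\ge2$, be bounded, smooth and uniformly convex. Let $\nu$ be its outer unit normal and $\kappa(x)$ the smallest principal curvature of $\partial\Omega$ at $x$. Given $\varphi\in C^\infty(\partial\Omega\times\mathbb R)$ and a measurable $f$ with $0<\lambda\le f\le\Lambda$, consider
$$
\det D^2u=f\quad\text{in }\Omega,\qquad u_\nu=\varphi(x,u)\quad\text{on }\partial\Omega. \tag{1.1}
$$
A *weak solution* is a convex $u\in C(\overline\Omega)$ that has Monge–Ampère measure $f\,dx$ and satisfies
$$
\lim_{s\downarrow0}\frac{u(x)-u(x-s\nu)}{s}=\varphi(x,u(x))\qquad\text{for all }x\in\partial\Omega .
$$

Lions, Trudinger and Urbas [LTU] obtained classical solutions for $f\in C^{1,1}$; see also [W, U]. Their estimate differentiates the equation twice. For Hölder $f$, Jian and Tu [JT] proved global $C^{2,\alpha}$ estimates for oblique problems when $n=2$. For $n\ge3$ they assume in addition that the solution has a quadratic upper bound in the tangential directions.

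Robin conditions also arise for convex hypersurfaces that meet a hyperplane at a constant angle $\theta$, as in the capillary Minkowski problem of Mei, Wang and Weng [MWW]. On the cap $\mathbb S^n_\theta=\{\zeta\in\mathbb S^n:\zeta_{n+1}\ge\cos\theta\}$, with outer conormal $\mu$, the capillary $L_p$ dual Minkowski problem reads
$$
\det(\nabla^2h+hI)=fh^{p-1}\big(h^2+|\nabla h|^2\big)^{\frac{n+1-q}2},\qquad \nabla_\mu h=\cot\theta\,h\ \text{ on }\partial\mathbb S^n_\theta. \tag{1.2}
$$
For $p>q$, $\theta<\pi/2$ and smooth $f$, it was solved by Gao [G] and by Hu, Hu and Yang [HHY]. Both proofs rest on a $C^2$ estimate obtained by differentiating the equation. This raises the following question.

> *Do the estimates of the interior theory hold up to a Neumann or Robin boundary, in all dimensions, with no derivative of $f$ and no a priori regularity of the solution?*

### 1.2. Main results

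**Theorem 1.1.** *Suppose that $\varphi_u<\kappa$ on $\partial\Omega\times\mathbb R$, and let $u$ be a weak solution of (1.1).*

1. *$u\in C^{1,\beta}(\overline\Omega)$ for every $\beta\in(0,\lambda/\Lambda)$, and $u\in W^{2,1+\varepsilon}(\Omega)$ for some $\varepsilon=\varepsilon(n,\lambda,\Lambda)>0$.*
2. *If $f\in C(\overline\Omega)$, then $u\in W^{2,p}(\Omega)$ for every $p<\infty$.*
3. *If $f$ is Dini continuous, then $u\in C^{1,1}(\overline\Omega)$.*
4. *If $f\in C^\alpha(\overline\Omega)$ with $0<\alpha<1$, then $u\in C^{2,\alpha}(\overline\Omega)$.*

*Each norm is bounded in terms of $\Omega,\varphi,\lambda,\Lambda,\|u\|_{L^\infty}$, the exponent, and the stated modulus of continuity of $f$.*

The pure Neumann condition $u_\nu=\varphi(x)$ is included, and strict convexity of $u$ is not assumed.

**Corollary 1.2.** *If $\sup\varphi_u<0$, then (1.1) has exactly one weak solution for each measurable $f$ with $\lambda\le f\le\Lambda$. It has the regularity stated in Theorem 1.1.*

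The next result describes what happens at and beyond the threshold $\varphi_u=\kappa$.

**Theorem 1.3.**

(a) *For $n\ge4$ there is a weak solution on the unit ball that is not $C^1$, with $f$ positive and Lipschitz and $\varphi_u\equiv\kappa$.*

(b) *Let $0<\delta<1$ and $\varphi_u<(1+\delta)\kappa$. Then assertions 2–4 of Theorem 1.1 hold for every weak solution in $C^{1,\delta}(\overline\Omega)$, and so does assertion 1 if $\delta<\lambda/\Lambda$. The bounds depend on $\delta$, but not on $\|u\|_{C^{1,\delta}}$.*

Problem (1.2) lies exactly at the threshold. Call a convex body $\mathcal B\subset\{x_{n+1}\ge0\}$ with support function $h$ a *weak solution* of (1.2) if:

- its base $\mathcal B\cap\{x_{n+1}=0\}$ contains a neighbourhood of the origin in that hyperplane;
- its surface area measure is concentrated on $\mathbb S^n_\theta\cup\{-E_{n+1}\}$, and on $\mathbb S^n_\theta$ it has the right-hand side of (1.2) as density.

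**Theorem 1.4.** *Let $n\ge2$ and $\theta\in(0,\pi/2)$, and let $f$ be measurable and bounded between positive constants.*

(a) *For all $p,q\in\mathbb R$, every weak solution of (1.2) satisfies the Robin condition classically, and $h\in C^{1,\beta}\cap W^{2,1+\varepsilon}$ on the closed cap for some $\beta,\varepsilon>0$. Moreover $h\in W^{2,r}$ for all $r<\infty$ if $f$ is continuous, $h\in C^{1,1}$ if $f$ is Dini, and $h\in C^{2,\alpha}$ if $f\in C^\alpha$.*

(b) *If $p>q$, there is exactly one weak solution.*

**Remark 1.5.** In (1.2) the gradient image is convex, so Theorem 1.4(a) can also be approached through the second boundary value problem [C3, CLW, CT]. For general $\varphi$ the gradient image need not be convex, and that route is not available for Theorem 1.1.

### 1.3. Outline of the proof

We estimate second differences by a maximum principle. Hung, Liu and Trudinger [HLT] recently used a three-point maximum principle to obtain interior Hessian estimates with Dini data. Here the difficulty is to keep the extremal points away from the boundary.

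For the condition $u_n=0$ on the boundary of $\{x_n>0\}$, our auxiliary function would be
$$
tu(x)+(1-t)u(y)-u(w)-K\psi(a)-\psi(a+b).
$$
Here $w$ is obtained by sliding $m=tx+(1-t)y$ towards the boundary, $a=t(1-t)|x-y|^2$, $b=m_n^2-w_n^2$, and $\psi$ is concave. The sliding replaces the usual estimate of $u_{\nu\nu}$. For a curved boundary we also move $m$ by a quadratic correction, which is a finite-difference form of the correction for mixed derivatives in [LTU].

The condition on $\varphi_u$ excludes boundary maxima. At an interior maximum, the strict concavity of $\psi$ forces $f(w)$ to exceed $f(x)^tf(y)^{1-t}$ by more than the oscillation of $f$ allows.

Section 2 sets up the sliding. Section 3 proves the $C^{1,\beta}$ and $C^{1,1}$ estimates. Section 4 deduces the Sobolev and Schauder estimates, using a covering idea of Mooney [M]. Section 5 completes the proofs.

## 2. Preliminaries

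In Sections 2–4 we assume that $u$ is a weak solution and that
$$
0\le\delta<1,\qquad \varphi_u<(1+\delta)\kappa,\qquad u\in C^{1,\delta}(\overline\Omega)\ \text{ if }\delta>0. \tag{2.1}
$$
Unless stated otherwise, $C$ and $O(\cdot)$ depend only on $\Omega,\varphi,\delta$ and a bound for $\|u\|_{L^\infty}$. For a symmetric matrix $A$ we write $A(\eta)=A\eta\cdot\eta$.

### 2.1. The domain and the gradient estimate

Fix a smooth defining function $\rho$, negative in $\Omega$ and positive outside $\overline\Omega$, such that
$$
D^2\rho\ge c_0I>0\ \text{ on }\overline\Omega,\qquad N:=D\rho=\nu\ \text{ on }\partial\Omega .
$$
Cut $\varphi$ off outside the range of $u$, and extend it to a compactly supported smooth function on $\mathbb R^n\times\mathbb R$. For $x\in\partial\Omega$, $y\in\overline\Omega$ and $r=|x-y|$, Taylor's formula gives
$$
\nu(x)\cdot(x-y)\ge\tfrac12\max\{c_0,\ \kappa(x)-Cr\}\,r^2. \tag{2.2}
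$$

**Lemma 2.1.** *$|Du|\le C$ in $\Omega$.*

*Proof.* Let $x\in\partial\Omega$. The line $s\mapsto(x-s\nu,\,u(x)-s\varphi)$ misses the interior of the epigraph and passes over interior points of $\Omega$. By separation, $u$ has a subgradient $P$ at $x$ with $P\cdot\nu=\varphi(x,u(x))$. Testing the supporting plane on an interior tangent ball of radius $\varrho$ gives $|P|\le\varphi+\varrho^{-1}\operatorname{osc}u$. The slopes of $u$ along a chord are bounded by such subgradients at its two ends. ∎

### 2.2. Sliding along the normal field

Let $X_s$ be the flow of $N$, and let $s_0$ be small. Suppose that $0\le s\le s_0$ and $w=X_s(z)\in\overline\Omega$. Since $\rho$ increases along the flow, the orbit from $z$ to $w$ stays in $\overline\Omega$. Solve
$$
U'(s')=\varphi(X_{s'}z,U(s')),\qquad U(s)=u(w),
$$
and put $u_s(z)=U(0)$. Thus $u_s(z)=H(z,s,u(w))$, where $H$ is smooth and $H(z,0,v)=v$. In particular, $u_s(z)$ is Lipschitz in $(z,s)$. Define also
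$$
b(z,s)=-2\int_0^s\rho(X_{s'}z)\,ds'+s^3 .
$$

**Lemma 2.2.** *Put $d=|\rho(z)|$ and $N=N(z)$. Then*
$$
s\le Cd,\quad C^{-1}s^2\le b\le(1+Cd)d^2,\quad |D_zb|\le Cs,\quad D_z^2b\le-c_0sI, \tag{2.3}
$$
$$
\begin{gathered}
b_s=2|\rho(w)|+3s^2,\qquad b_s-N\cdot D_zb=2d+3s^2,\\
b_{ss}=-2+O(d),\qquad N\cdot D_zb_s=-2+O(d).
\end{gathered} \tag{2.4}
$$
*If $u$ is differentiable at $w$, then*
$$
\partial_su_s=H_v\,\big(N(w)\cdot Du(w)-\varphi(w,u(w))\big)=N\cdot Du_s-\varphi(z,u_s). \tag{2.5}
$$
*If $u$ is twice differentiable at $w$, put $B_0=H_v\,(DX_s)^TD^2u(w)\,DX_s$. Then $D^2u_s=B_0+O(s)$, and there is a number $G=O(1)$ such that*
$$
N\cdot D\partial_su_s=D^2u_s(N)-G,\qquad \partial_s^2u_s=D^2u_s(N)-G-\varphi_u\,\partial_su_s. \tag{2.6}
$$

*Proof.* Along the orbit $\rho'=|N|^2$, and $|N|^2+|\rho|\ge C^{-1}$ on $\overline\Omega$. Hence $|\rho(X_{s'}z)|\ge C^{-1}(s-s')$, which gives $s\le Cd$ and $s^2\le Cb$. On the orbit $|N|^2=1+O(d)$, so
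$$
b\le2\int_0^s|\rho||N|^2\,ds'+Cd^3\le d^2+Cd^3 .
$$
The rest of (2.3) and (2.4) follows by differentiating $b$ and using $X_s=\mathrm{id}+O(s)$ in $C^2$.

The first identity in (2.5) follows from $H_s=-H_v\varphi(w,\cdot)$. The second is the differential equation for $U$ with $w$ held fixed. Differentiating it gives (2.6), with $G=(\varphi_x+\varphi_uDu_s-D^2\rho\,Du_s)\cdot N$. Finally, $H-v=O(s)$ in $C^2$, which gives the formula for $D^2u_s$. These computations involve only the first or second order Taylor polynomial of $u$ at $w$, so pointwise differentiability suffices. ∎

## 3. $C^{1,\beta}$ and $C^{1,1}$ estimates

Let $\omega_f$ be continuous, concave and nondecreasing on $[0,\infty)$, with
$$
|\log f(x)-\log f(y)|\le\omega_f(|x-y|).
$$
We allow $\omega_f(0)>0$, so $\omega_f\equiv\log(\Lambda/\lambda)$ is always admissible.

**Theorem 3.1.** *Assume (2.1), and let $\epsilon_0\in(0,1)$. There are $R,r_0>0$, independent of $f$, with the following property. Let $\omega:(0,1]\to(0,1-\delta]$ be continuous, and suppose that*
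$$
\omega(\sigma)\ge\sqrt\sigma,\qquad 1-e^{-\omega_f(R\sigma)}\le(1-\epsilon_0)\,\omega(\sigma)\qquad\text{for }0<\sigma\le\sigma_0. \tag{3.1}
$$
*Define $\psi_0$ by $\psi_0(0)=0$ and $\psi_0'(c)=\exp\int_{\sqrt c}^1\omega(\sigma)\,d\sigma/\sigma$. Then*
$$
u(x)+u(y)-2u\big(\tfrac{x+y}2\big)\le C_1\psi_0(|x-y|^2)\qquad\text{for }x,y\in\overline\Omega,\ |x-y|\le r_0,
$$
*where $C_1$ depends only on $\Omega,\varphi,\delta,\|u\|_{L^\infty},\epsilon_0$ and $\sigma_0$.*

*Proof.* By (2.1), we can choose $\gamma\in(-1,\delta)$ and a smooth $\bar\kappa>0$ such that
$$
\varphi_u(x,v)\le(1+\gamma)\bar\kappa(x),\qquad \bar\kappa(x)<\kappa(x)\qquad\text{for }x\in\partial\Omega,\ |v|\le\|u\|_{L^\infty}. \tag{3.2}
$$
Put $\chi=\gamma\bar\kappa\rho$. We shall choose large constants $M$, $K$ and $L$, in this order. The constant $M$ will depend only on the data. No constant $C$ depends on $K$ or $L$.

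For $x,y\in\overline\Omega$ and $t\in[0,1]$, set
$$
\xi=x-y,\quad r=|\xi|,\quad \tau=t(1-t),\quad m=tx+(1-t)y,\quad v=tu(x)+(1-t)u(y).
$$
With $\rho$, $\varphi$ and their derivatives evaluated at $m$ and $(m,v)$, define
$$
\begin{aligned}
z&=m+\tau(N\cdot\xi)(\varphi_u\xi-D^2\rho\,\xi),\\
V&=v-\tau(N\cdot\xi)(\varphi_x\cdot\xi)+M\tau r^2\rho,\\
a&=\tau r^2\big[1+(1-2t)(\chi(x)-\chi(y))\big].
\end{aligned}
$$
The convexity of $\rho$ and $\rho(x),\rho(y)\le0$ give $\tau|N\cdot\xi|\le|\rho(m)|$. Hence
$$
|z-m|\le C\min\{\tau r^2,\ r|\rho(m)|\}. \tag{3.3}
$$
For $r\le r_0$ with $r_0$ small, $\rho(z)$ and $\rho(m)$ are therefore comparable, and so are $a$ and $\tau r^2$.

Let $\mathcal D$ be the compact set of all $(x,y,t,s)$ with $r\le r_0$, $0\le s\le s_0$ and $w:=X_s(z)\in\overline\Omega$. Put $c=a+b(z,s)$; we may assume $c\le1$. The auxiliary function is
$$
Z=V-u_s(z)-K\psi(a)-\psi(c),\qquad \psi(c)=L\psi_0(c)+\mu_0\,c^{(1+\gamma)/2},\quad\mu_0\ge0 .
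$$
It is invariant under $(x,y,t)\mapsto(y,x,1-t)$, and it vanishes where $c=0$. Since $\omega\le1-\gamma$, we have
$$
\psi'\ge L,\qquad c\psi'\le\psi\le\tfrac2{1+\gamma}\,c\psi',\qquad -2c\psi''\ge\omega(\sqrt c)\,\psi'. \tag{3.4}
$$

It suffices to show that $Z\le0$ when $\mu_0=0$. Indeed, the choice $s=0$, $t=\frac12$ then gives the theorem, because $\psi_0(c)\ge c$. Suppose that this fails.

**Step 1. A touching point.** By Lemma 2.1, (2.1) and (2.5),
$$
V-u(z)\le C_u\tau r^{1+\delta},\qquad u(z)-u_s(z)\le C_u\int_0^s|\rho(X_{s'}z)|^\delta ds'\le C_us^{1-\delta}b^\delta,
$$
where $C_u$ may depend on $\|u\|_{C^{1,\delta}}$. Thus $V-u_s(z)\le C_uc^{(1+\delta)/2}$. Since $\gamma<\delta$, there is $\mu_0>0$ for which $Z\le0$ on $\mathcal D$, with equality at some point where $c>0$. We fix this $\mu_0$ and this point. The constant $C_u$ is not used again.

At this point put
$$
L_2=2\psi'(c),\qquad L_1=2K\psi'(a)+L_2 .
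$$
If $a>0$, then
$$
2KL\le KL_2\le L_1\le2(K+1)\psi'(a). \tag{3.5}
$$
If $a=0$, we replace $x$ and $y$ by $m$ and take $t=\frac12$. In that case we use only variations that keep $x=y$, and all terms containing $L_1$ or $\psi''(a)$ are absent.

The inequality $Z\le0$ at $(z,z,t,s)$ and at $(x,y,t,0)$ gives
$$
K\psi(a)\le V-u(z)\le(K+1)\psi(a). \tag{3.6}
$$
By Lemma 2.1, $V-u(z)\le C\tau r$ and $\psi(c)\le V-u_s(z)\le C\sqrt c$. Combining these with (3.4)–(3.6), we obtain
$$
L_1r\le C,\qquad L_2s\le CL_2\sqrt c\le C. \tag{3.7}
$$
These constants do not depend on $M$, because $M\tau r^2\rho\le0$. In particular, $r<r_0$, $s<s_0$ and $\sqrt c<\sigma_0$ when $L$ is large.

We now record the variation formulas, for the moment assuming that the derivatives exist. Freeze $L_1$ and $L_2$, and put $g(z,s)=u_s(z)+\frac12L_2b(z,s)$. Let $P$ be the value of $D_zg$ at the point. By (2.3) and (3.7), $|P|\le C$. With $P$ also frozen, define
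$$
\mathcal E=V-P\cdot z-\tfrac12L_1a=v-P\cdot m+\tau Q(\xi)-\tfrac12L_1a,
$$
where $Q=Q_{m,v}$ is the symmetric matrix given by
$$
Q(\xi)=-(N\cdot\xi)(Y\cdot\xi)+M\rho|\xi|^2,\qquad Y=\varphi_x+\varphi_uP-D^2\rho\,P .
$$
Along any curve through the point with $\ddot s=0$,
$$
\dot Z=\dot{\mathcal E}-g_s\dot s,\qquad
\ddot Z=\ddot{\mathcal E}-D^2g\big((\dot z,\dot s)\big)+K|\psi''(a)|\dot a^2+|\psi''(c)|\dot c^2. \tag{3.8}
$$

**Step 2. The point $w$ is interior.** If $s=0$, then $a>0$. So $m\in\Omega$, and $w=z\in\Omega$ by (3.3).

Suppose that $s>0$ and $w\in\partial\Omega$. The boundary condition and (2.5) show that the left derivative of $u_s(z)$ in $s$ is zero. By (2.4), the left derivative of $Z$ is then $-\frac32L_2s^2<0$, which is impossible at a maximum. Hence $w$, $z$ and $m$ lie in $\Omega$.

**Step 3. The points $x$ and $y$ are interior.** By Step 2 and symmetry, it suffices to exclude $a>0$, $x\in\partial\Omega$. In that situation put $\nu=\nu(x)$ and $\ell=\nu\cdot\xi$. By (2.2) and the convexity of $\rho$,
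$$
r^2\le C\ell,\qquad |\rho(m)|\le(1-t)\ell .
$$

Consider the convex cone of variations in which $x$ moves in the direction $-\nu$, $t$ varies freely, and $\dot s\ge0$. The one-sided derivative of $Z$ on this cone is nonpositive. It is the minimum of the linear expressions obtained by substituting an element of $\partial u(w)$ for $Du(w)$. By the minimax theorem, a single element makes that expression nonpositive on the whole cone. We use this element to define $Du_s$ and $P$.

The variation of $s$ gives $g_s\ge0$. By (2.3)–(2.5) and (3.3), this implies
$$
N(m)\cdot P-\varphi(m,u(m))\ge-CL_2|\rho(m)|\ge-CL_2(1-t)\ell. \tag{3.9}
$$
The variation of $t$, together with (3.7), gives
$$
u(x)-u(y)-P\cdot\xi=\tfrac12L_1(1-2t)r^2+O(r^2). \tag{3.10}
$$
For the variation of $x$, note that $N(m)\cdot\nu=1+O(r)$ and $N(m)\cdot\xi=O(\ell)$. So the derivative of $Q(\xi)$ in the direction $\nu$ is $-Y\cdot\xi+O(\ell)$. After division by $t$, we get
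$$
\varphi(x,u(x))-P\cdot\nu-(1-t)Y\cdot\xi\ge(1-t)\Big[(L_1-C)\ell+\tfrac12L_1\gamma\bar\kappa(x)(1-2t)r^2\Big]. \tag{3.11}
$$

Add (3.9) and (3.11). Since $x-m=(1-t)\xi$, Taylor's formula and the definition of $Y$ show that the sum of the left sides is
$$
\varphi_u(x,u(x))\,D+O\big((1-t)r^2\big),\qquad D:=u(x)-u(m)-P\cdot(x-m).
$$
By (3.4)–(3.7),
$$
v-u(m)=\tfrac12L_1\tau r^2\big(\vartheta+O(K^{-1})\big)\qquad\text{for some }\vartheta\in\big[1,\tfrac2{1+\gamma}\big].
$$
Also $D=v-u(m)+(1-t)(u(x)-u(y)-P\cdot\xi)$. So (3.10) yields
$$
D=\tfrac12L_1(1-t)r^2\big(\vartheta t+1-2t+O(K^{-1})\big).
$$
Here $\vartheta t+1-2t\ge0$. Divide the summed inequality by $\frac12L_1(1-t)r^2$, and use (3.2) and $L_2\le L_1/K$. The result is
$$
\bar\kappa\,\big[2t+(1+\gamma)(1-2t)\big]+\frac CK\ \ge\ \Big(1-\frac CK\Big)\frac{2\ell}{r^2}+\gamma\bar\kappa(1-2t).
$$
The terms containing $t$ cancel. By (2.2) and $r\le C/K$, we are left with $\bar\kappa(x)\ge\kappa(x)-C/K$. This contradicts (3.2) when $K$ is large.

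**Step 4. Reduction to points of twice differentiability.** We distinguish two cases, each with its own free variables.

- *Case 1:* $s\le K\sqrt a$. The free variables are $(x,y,t)$, and we put $\sigma=\sqrt a$.
- *Case 2:* $s>K\sqrt a$. The free variables are $(m,s)$, with $\xi$ and $t$ fixed, and we put $\sigma=\sqrt c$.

In both cases $0<\sigma\le C/L$, and the maximum is interior in the free variables.

In the term $u_s(z)$ only, replace $u$ by
$$
u^{j}(w)=\min_{w'}\big\{u(w')+\tfrac j2|w-w'|^2\big\}.
$$
This function is convex and $C^{1,1}$, with the same gradient bound as $u$ near $w$. The minimizer $w'$ is a 1-Lipschitz function of $w$, and $Du^j(w)\in\partial u(w')$. Hence, almost everywhere, $\det D^2u^j(w)\le\sup_{B_{C/j}(w)}f$.

The modified $Z$ is a $C^{1,1}$ function of the free variables and of $v$, and it is increasing in $v$. Since $v$ is semiconvex and Lipschitz, $Z$ is semiconvex. For fixed $\xi,t,s$, the maps $m\mapsto x,y,w$ are bi-Lipschitz, so null sets pull back to null sets.

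Subtract a quartic term to localize the maximum, and apply the theorems of Alexandrov and Jensen [CIL, Appendix]. We obtain points converging to the touching point as $j\to\infty$, at which:

- $u$ is twice differentiable at $x$ and $y$, with $\det D^2u=f$ there;
- $u^j$ is twice differentiable at $w$ and satisfies the determinant bound;
- $DZ=o(1)$ and $D^2Z\le o(1)$ in the free variables.

We compute at these points, and suppress $j$ and the terms $o(1)$. This is harmless. The curves used below have derivatives bounded uniformly in $j$, and each inequality has a margin or an error term that stays positive as $j\to\infty$.

**Step 5. Translations.** Put $\varpi=1+\tau\,\partial_vQ(\xi)=1+O(\tau r^2)$, and
$$
H_x=\varpi D^2u(x),\qquad H_y=\varpi D^2u(y),\qquad A=tH_x+(1-t)H_y .
$$
Translate $x$ and $y$ with the same velocity $\eta$. Then $\dot z=T\eta$, where $T=I+O(\tau r^2)$, and $\ddot a=O(\tau r^3|\eta|^2)$. By (3.7),
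$$
\ddot{\mathcal E}\ge A(\eta)+(c_0M-C)\tau r^2|\eta|^2,
$$
with $C$ independent of $M$. We fix $M$ so that
$$
\ddot{\mathcal E}\ge A(\eta)+\tau r^2|\eta|^2. \tag{3.12}
$$
For large $L$, Lemma 2.2 gives $D_z^2g\le B_0-sI$. So (3.8) implies
$$
0<A\le B:=T^TB_0T .
$$
The eigenvalues of $A$ relative to $B$ lie in $(0,1]$, and each is therefore at least their product. Thus $A(\eta)/B(\eta)\ge\det A/\det B$ for all $\eta\ne0$.

By the concavity of $\log\det$,
$$
\log\det A-\log\det B\ge t\log f(x)+(1-t)\log f(y)-\log f(w)-C(\tau r^2+s).
$$
Moreover $t|x-w|+(1-t)|y-w|\le C(\tau r+s)\le CK\sigma$. Take $R=CK$ with $C$ large. The concavity of $\omega_f$ and (3.1) give
$$
\frac{A(\eta)}{B(\eta)}\ge e^{-\omega_f(R\sigma)}-R\sigma\ge1-\big(1-\epsilon_0+R\sqrt\sigma\big)\,\omega(\sigma)\qquad\text{for all }\eta\ne0. \tag{3.13}
$$

In each case we shall find $\eta$ with
$$
\frac{A(\eta)}{B(\eta)}\le1-\big(1-CK^{-1}-CL^{-1/4}\big)\,\omega(\sigma). \tag{3.14}
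$$
This contradicts (3.13) once $K$, and then $L$, are large enough.

**Step 6. Proof of (3.14) in Case 1.** Put $e=\xi/r$ and $\tilde L=L_1-2Q(e)=L_1+O(1)$. The first order conditions in $x$, $y$ and $t$ are
$$
\begin{aligned}
Du(x)&=P+(1-t)(L_1\xi-2Q\xi)+O(L_1r^2),\\
Du(y)&=P-t(L_1\xi-2Q\xi)+O(L_1r^2),\\
(u(x)-u(y))/r&=P\cdot e+\tfrac12(1-2t)\tilde Lr+O(L_1r^2).
\end{aligned} \tag{3.15}
$$
We use three variations in (3.8).

*(a) Moving the middle point.* Fix $x,y$ and take $\dot t=1/r$. Then $\ddot{\mathcal E}=\tilde L+O(L_1r)$ and $\dot z=e+O(r)$. For $\eta=T^{-1}\dot z=e+O(r)$, we obtain
$$
B(\eta)\ge\tilde L-CL_1r. \tag{3.16}
$$

*(b) Moving the ends.* Fix $t$, and take $\dot x=(1-t)\zeta+\zeta'$ and $\dot y=-t\zeta+\zeta'$. Then $\dot z=T\zeta'+O(\tau r|\zeta|)$. Choose $\zeta'=O(\tau r|\zeta|)$, linear in $\zeta$, so that $\dot z=0$. Then (3.8) gives
$$
tH_x(\dot x)+(1-t)H_y(\dot y)\le CL_1\tau|\zeta|^2 .
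$$
Both matrices are nonnegative, $\dot x=(1-t)(I+O(r))\zeta$, and $\dot y=-t(I+O(r))\zeta$. Hence
$$
|H_x|+|H_y|\le CL_1/\tau. \tag{3.17}
$$

*(c) Stretching the chord.* Consider the curve
$$
x_h=x+h(e+\zeta'),\qquad y_h=y-h(e-\zeta'),\qquad t_h=\frac{tr+h}{r+2h}.
$$
Along it, $e$ is constant, $m_h=m+h\zeta'$, and $(\tau r^2)_h=(tr+h)((1-t)r+h)$. Choose $\zeta'=O(r)$ so that $\dot z=0$. We have
$$
\dot t=\frac{1-2t}r,\qquad \ddot t=-\frac{4\dot t}r,\qquad \dot a=r+O(r^2),\qquad \ddot a=2+O(r).
$$
The part of $\ddot v$ that contains no Hessian is
$$
2\dot t\Big[(Du(x)+Du(y))\cdot e-\frac{2(u(x)-u(y))}r+(Du(x)-Du(y))\cdot\zeta'\Big],
$$
and by (3.15) it is $O(L_1r)$. Therefore
$$
\ddot{\mathcal E}=tH_x(e+\zeta')+(1-t)H_y(e-\zeta')-\tilde L+O(L_1r).
$$
By (3.4), (3.5) and $r\le C/K$, we have $K|\psi''(a)|\dot a^2\ge(1-C/K)L_1\omega(\sigma)/(4\tau)$. So (3.8) gives
$$
0\le tH_x(e+\zeta')+(1-t)H_y(e-\zeta')\le\tilde L+CL_1r-\Big(1-\frac CK\Big)\frac{L_1\omega(\sigma)}{4\tau}. \tag{3.18}
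$$

In particular $\omega(\sigma)\le C\tau$. Since $\omega(\sigma)\ge\sqrt\sigma$,
$$
r\le C\sigma/\sqrt\tau\le C\sigma^{3/4}\le CL^{-1/4}\omega(\sigma).
$$
By (3.17), replacing $e\pm\zeta'$ by $\eta$ in (3.18) costs at most $CL_1r/\tau$. Using $4\tau\le1$ and (3.16), we conclude that
$$
A(\eta)\le\tilde L-\big(1-CK^{-1}-CL^{-1/4}\big)L_1\omega(\sigma),\qquad B(\eta)\ge\tilde L-CL^{-1/4}L_1\omega(\sigma).
$$
This proves (3.14).

**Step 7. Proof of (3.14) in Case 2.** Put $d=|\rho(z)|$ and $N=N(z)$. The condition $g_s=0$ reads $\partial_su_s=-\frac12L_2b_s$. Since $|\partial_su_s|\le C$, (2.4) and (3.7) give
$$
d\le|\rho(w)|+Cs\le C/L,\qquad \partial_su_s=O(L_2d).
$$
Put $\tilde L=L_2+G$, with $G$ as in Lemma 2.2. By (2.4) and (2.6),
$$
g_{ss}=B_0(N)-\tilde L+O(L_2d),\qquad D^2g\big((-N,1)\big)=\tilde L+O(L_2d).
$$

Let $\eta=T^{-1}N$. Varying $s$ alone gives $g_{ss}\ge0$, that is,
$$
B(\eta)\ge\tilde L-CL_2d .
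$$
Next take $\dot s=1$ and translate $x,y$ with velocity $-\eta$, so that $\dot z=-N$. Since $a<s^2/K^2$, (2.3) and (2.4) give
$$
\dot c=2d+O(d^2),\qquad c\le(1+Cd+CK^{-2})\,d^2 .
$$
From (3.8), (3.12) and (3.4) we obtain
$$
A(\eta)\le\tilde L+CL_2d-(1-Cd)L_2\Theta,\qquad \Theta:=\omega(\sigma)\,d^2/c .
$$
Now $\Theta\ge d^2c^{-3/4}\ge\frac12\sqrt d$. So the errors $CL_2d$ in the bounds for $A(\eta)$ and $B(\eta)$ are at most $CL^{-1/2}L_2\Theta$. Since also $\Theta\ge(1-Cd-CK^{-2})\omega(\sigma)$, (3.14) follows. This completes the proof. ∎

**Corollary 3.2.** *Assume (2.1). Then $\|u\|_{C^{1,\beta}(\overline\Omega)}$ is bounded, with the dependence stated in Theorems 1.1 and 1.3, in each of these cases:*

1. *$\beta>0$ and $\delta\le\beta<\lambda/\Lambda$;*
2. *$f$ is continuous on $\overline\Omega$ and $\delta<\beta<1$;*
3. *$f$ is Dini continuous and $\beta=1$.*

*Proof.* In the first two cases take $\omega\equiv1-\beta$, so that $\psi_0(c)=\frac2{1+\beta}c^{(1+\beta)/2}$. Condition (3.1) holds in the first case with $\omega_f\equiv\log(\Lambda/\lambda)$ and $\epsilon_0$ small. It holds in the second with $\omega_f(0)=0$ and $\epsilon_0=\frac12$.

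In the third case choose $\omega_f$ concave and Dini. Take $\epsilon_0=\frac12$ and $\omega(\sigma)=\min\{1-\delta,\,2\omega_f(R\sigma)+\sqrt\sigma\}$. Then $\psi_0(c)\le Cc$.

In all cases,
$$
u(x)+u(y)-2u\big(\tfrac{x+y}2\big)\le C|x-y|^{1+\beta}\qquad\text{on }\overline\Omega .
$$
Hence the convex function $u$ is differentiable in $\Omega$. Let $l_x$ be its tangent affine function at $x$. Iterating the inequality along a segment gives $0\le u(y)-l_x(y)\le C|x-y|^{1+\beta}$. If $r=|x-x'|$, it follows that $|l_x-l_{x'}|\le Cr^{1+\beta}$ on $B_r(x)\cap\Omega$. This set contains a ball of radius $r/C$, so $|Du(x)-Du(x')|\le Cr^\beta$. ∎

## 4. $W^{2,p}$ and $C^{2,\alpha}$ estimates

In this section, constants may also depend on $\lambda,\Lambda,\beta$ and $\|u\|_{C^{1,\beta}}$. For $x\in\Omega$ put
$$
S_h(x)=\{y\in\Omega:u(y)<l_x(y)+h\},\qquad \bar h(x)=\min_{\partial\Omega}(u-l_x).
$$
We use the following standard facts about sections; see [F, Chapter 4].

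- **(S1)** $|S_h(x)|\le Ch^{n/2}$, whether or not the section reaches $\partial\Omega$.
- **(S2)** There is $\vartheta=\vartheta(n,\lambda,\Lambda)\in(0,1)$ with this property. If $S_{2k}(x),S_{2k}(x')\Subset\Omega$ and $S_{\vartheta k}(x)$ meets $S_{\vartheta k}(x')$, then $x'\in S_k(x)$.
- **(S3)** If $S_{2k}(x)\Subset\Omega$ has minimal width $W$, then $u\in W^{2,p}(S_k(x))$ and
$$
\int_{S_k(x)}|D^2u|^p\le C\,(k/W^2)^p\,|S_k(x)| .
$$
This holds for $1\le p\le1+\varepsilon_1(n,\lambda,\Lambda)$ by [DFS, Sc]. If $f\in C(\overline\Omega)$, it holds for every finite $p$ by [C1], with $C$ depending also on $p$ and the modulus of $f$.

The inequality in (S3) is the normalized interior estimate after an affine change of variables. The next lemma shows that sections which reach the boundary at a small height carry little of the measure $\Delta u$. The device of adding a paraboloid is taken from [M].

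**Lemma 4.1.** *Suppose that $u\in C^{1,\beta}(\overline\Omega)$. Let $E_h$ be the union of all $S_h(x)$ with $\bar h(x)\le h$. Then $\Delta u(E_h)\le Ch^{\beta^2/4}$.*

*Proof.* We may assume that $h$ is small. Put $r=2\sqrt h$ and $d=r^{\beta/2}$. By the divergence theorem, $\Delta u(B_\varrho\cap\Omega)\le C\varrho^{n-1+\beta}$ for every ball $B_\varrho$. So the boundary strip of width $d$ has $\Delta u$-measure at most $Cd^\beta$.

Let $y\in S_h(x)$ lie outside this strip, with $\bar h(x)\le h$. The closure of the convex set $S=S_{2h}(x)$ contains a segment of length $d$ starting at $y$. Put $S'=S\cap B_r(y)$, and take points $y_i$ on the segment at spacing $2r$. The sets $\frac12(S'+y_i)$ are disjoint and contained in $S$. By (S1),
$$
|S'|\le Cr^{n+1}/d .
$$

The function $\tilde u=u-l_x+\frac12|\cdot-y|^2$ satisfies $\tilde u(y)<h$ and $\{\tilde u<2h\}\subset S'\Subset\Omega$. Alexandrov's estimate gives
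$$
|D\tilde u(B_r(y))|\ge C^{-1}h^n/|S'|\ge C^{-1}d\,r^{n-1}.
$$
The Monge–Ampère measure of $\tilde u$ is that of $u+\frac12|\cdot|^2$, and its total mass is bounded. A maximal disjoint family of such balls $B_r(y)$ therefore has at most $Cr^{1-n}/d$ members. The doubled balls cover the part of $E_h$ outside the strip. Thus
$$
\Delta u(E_h)\le C\big(d^\beta+r^\beta/d\big)\le Ch^{\beta^2/4}.\qquad∎
$$

**Proposition 4.2.** *Suppose that $u\in C^{1,\beta}(\overline\Omega)$, that (S3) holds for some $p>1$, and that*
$$
(p-1)\frac{1-\beta}{1+\beta}<\frac{\beta^2}4 .
$$
*Then $\|u\|_{W^{2,p}(\Omega)}\le C$.*

*Proof.* Let $F_h=\{h/2<\bar h\le h\}$ and $k=h/4$. Choose a maximal family of points $x_i\in F_h$ for which the sections $S_i=S_{\vartheta k}(x_i)$ are disjoint. These sections lie in $E_h$. By (S2), the sections $S_k(x_i)$ cover $F_h$. The minimal width $W_i$ of $S_{2k}(x_i)$ is at least $C^{-1}k^{1/(1+\beta)}$.

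The concave function $\phi=\vartheta k+l_{x_i}-u$ vanishes on $\partial S_i$. Integration by parts and the Poincaré inequality in a slab give
$$
k\,\Delta u(S_i)\ge\int_{S_i}|D\phi|^2\ge W_i^{-2}\int_{S_i}\phi^2\ge C^{-1}k^2W_i^{-2}\,|S_k(x_i)| .
$$
Together with (S3) and Lemma 4.1, this yields
$$
\int_{F_h}|D^2u|^p\le C\sum_i\Big(\frac k{W_i^2}\Big)^{p-1}\Delta u(S_i)\le Ch^{\frac{\beta^2}4-(p-1)\frac{1-\beta}{1+\beta}} .
$$
Now sum over dyadic $h$. The remaining set $\{\bar h=0\}$ lies in every $E_h$, so the nonnegative matrix-valued measure $D^2u$ gives it no mass. ∎

**Proposition 4.3.** *Assume (2.1) and $f\in C^\alpha(\overline\Omega)$. Then $\|u\|_{C^{2,\alpha}(\overline\Omega)}\le C$, where $C$ depends also on $\alpha$ and $\|f\|_{C^\alpha}$.*

*Proof.* By Corollary 3.2 and $f\ge\lambda$, we have $C^{-1}I\le D^2u\le CI$ almost everywhere. Hence $u$ is a viscosity solution of $\mathcal F(D^2u)=f^{1/n}$, where
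$$
\mathcal F(X)=\min\big\{\tfrac1n\operatorname{tr}(\mathsf aX):\ \det\mathsf a=1,\ C'^{-1}I\le\mathsf a\le C'I\big\}
$$
and $C'$ is large. This operator is concave and uniformly elliptic, and the Neumann datum $\varphi(x,u(x))$ is $C^{1,1}$. For such operators, with $C^{\alpha'}$ right-hand side and $C^{1,\alpha'}$ Neumann datum, viscosity solutions satisfy a $C^{2,\alpha'}(\overline\Omega)$ estimate when $\alpha'$ is small [LZ]. Fix such an $\alpha'<\alpha$.

To raise the exponent, choose smooth $f_j\to f$ in $C^{\alpha'}$ and $g_j\to u_\nu+u$ in $C^{1,\alpha'}$, bounded in $C^\alpha$ and $C^{1,\alpha}$ respectively. The inverse function theorem and linear oblique theory [GT, §6.7] give smooth $u_j\to u$ in $C^{2,\alpha'}$ with
$$
\det D^2u_j=f_j,\qquad \partial_\nu u_j+u_j=g_j .
$$
On balls of a fixed small radius, $\log\det D^2u_j$ is a constant-coefficient linear operator applied to $u_j$, plus a function of $D^2u_j$ whose Lipschitz constant is as small as we wish. The linear Schauder estimate, applied with a partition of unity, then gives $[D^2u_j]_\alpha\le\frac12[D^2u_j]_\alpha+C$. Let $j\to\infty$. ∎

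## 5. Proofs of the main results

**Proof of Theorems 1.1 and 1.3(b).** These are the cases $\delta=0$ and $\delta>0$ of (2.1). Corollary 3.2 gives the $C^{1,\beta}$ and $C^{1,1}$ assertions. Proposition 4.2 with $\beta=\lambda/(2\Lambda)$ and $p$ close to $1$ gives $W^{2,1+\varepsilon}$. If $f$ is continuous, $\beta$ can be taken arbitrarily close to $1$, and Proposition 4.2 then applies to every finite $p$. Assertion 4 is Proposition 4.3. ∎

**Proof of Corollary 1.2.** Choose smooth $f_j\to f$ almost everywhere, with $\lambda\le f_j\le\Lambda$. For smooth positive data and $\sup\varphi_u<0$, problem (1.1) has a smooth convex solution $u_j$ by [LTU].

At a boundary maximum of $u_j$ we have $\varphi(x,u_j)\ge0$. Choose $C_0$ with $\det D^2(C_0\rho)>\Lambda$. Then $u_j-C_0\rho$ attains its minimum on the boundary, where $\varphi(x,u_j)\le C_0$. These two facts bound $\|u_j\|_{L^\infty}$. By Theorem 1.1, a subsequence converges in $C^1(\overline\Omega)$, and the limit is a weak solution.

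Any two weak solutions $u_1,u_2$ belong to $C^1(\overline\Omega)$ by Theorem 1.1. By the comparison principle, $u_1-u_2$ attains its maximum at a boundary point. There $\varphi(x,u_1)\ge\varphi(x,u_2)$, so the maximum is nonpositive. By symmetry, $u_1=u_2$. ∎

**Proof of Theorem 1.3(a).** We use a singular solution of Pogorelov–Caffarelli type (cf. [M]). Write $x=(x',x_4,x'')\in\mathbb R^3\times\mathbb R\times\mathbb R^{n-4}$. On the unit ball put
$$
u=|x'|+|x'|^2g+\tfrac12|x''|^2,\qquad g=1+\tfrac14x_4^2 .
$$
Each summand is convex there. Off $\{x'=0\}$,
$$
\det D^2u=(1+2|x'|g)^2\big(1-\tfrac34x_4^2\big).
$$
The subgradients at interior points of $\{x'=0\}$ have vanishing fourth component, so this set carries no Monge–Ampère mass. At every boundary point,
$$
u_\nu=u+|x'|^2\big(1+\tfrac34x_4^2\big)+\tfrac12|x''|^2 .
$$
Thus $\varphi$ is a polynomial with $\varphi_u=1=\kappa$, while $u\notin C^1$. ∎

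**Proof of Theorem 1.4.** *Regularity.* Let $\Omega=B_{\tan\theta}$ and $u(x)=h(x,1)$, where $h$ is extended 1-homogeneously. Put $u^*(y)=\max_{\overline\Omega}(x\cdot y-u(x))$. A convex body is the intersection of its supporting half-spaces with normals in the support of its surface area measure. Hence
$$
\mathcal B=\{(y,t):0\le t\le-u^*(y)\}.
$$
By the definition of a weak solution, $Du^*$ pushes Lebesgue measure on the convex set $\Omega^*=\{u^*<0\}$ forward to $F[u]\,dx$ on $\Omega$, where
$$
F[u]=f\,(1+|x|^2)^{-\frac{n+p+1}2}\,u^{p-1}\big(|Du|^2+(u-x\cdot Du)^2\big)^{\frac{n+1-q}2}.
$$
Since $u$ is positive and Lipschitz, $F[u]$ lies between positive constants.

For such densities on bounded convex domains, Caffarelli's theorem [C3] says that the gradient map is a bi-Hölder homeomorphism of the closures, and that the potentials are Alexandrov solutions. Therefore $u\in C^{1,\delta}(\overline\Omega)$ for all small $\delta>0$, $\det D^2u=F[u]$, and $Du(\partial\Omega)=\partial\Omega^*$. On $\partial\Omega$ this gives $x\cdot Du-u=u^*(Du)=0$, that is,
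$$
u_\nu=\cot\theta\,u=\kappa u .
$$
This is the Robin condition in (1.2), and Theorem 1.3(b) applies. The factor $F[u]/f$ is Hölder continuous, which gives the assertions for measurable, continuous and Dini $f$. If $f\in C^\alpha$, then $u\in C^{1,1}$. Hence $F[u]\in C^\alpha$, and $u\in C^{2,\alpha}$.

*Existence.* Let $p>q$. Approximate $f$ almost everywhere by smooth $f_j$ with the same bounds. By [G, HHY], problem (1.2) has positive smooth strictly convex solutions $h_j$. By [G, Lemmas 3.1 and 3.2], $C^{-1}\le h_j\le C$ and $|\nabla h_j|\le C$, uniformly in $j$. A subsequence of the corresponding bodies converges, and $\nabla h_j$ converges almost everywhere. By the weak continuity of surface area measures and dominated convergence, the limit is a weak solution.

*Uniqueness.* Let $u_1,u_2$ correspond to two weak solutions, and suppose that $\max u_1/u_2>1$. For small $\epsilon>0$ put
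$$
\varrho=\max\frac{u_1}{u_2-\epsilon}\ \ge\ \max\frac{u_1}{u_2}.
$$
By the Robin condition, $u_1/(u_2-\epsilon)$ has negative outer normal derivative on $\partial\Omega$. So the set $\Sigma$ where it equals $\varrho$ is compact in $\Omega$. On $\Sigma$ we have $Du_1=\varrho Du_2$ and $u_1=\varrho u_2+O(\epsilon)$. Hence
$$
\frac{F[u_1]}{\varrho^nF[u_2]}=\varrho^{p-q}+O(\epsilon)>1\qquad\text{on }\Sigma .
$$
The density $f$ cancels in this quotient, so the quotient is continuous. It therefore exceeds $1$ on $U=\{u_1>\varrho(u_2-\epsilon)-\epsilon'\}\Subset\Omega$ when $\epsilon'>0$ is small. On the other hand $Du_1(U)\subset\varrho Du_2(U)$, which gives $\int_UF[u_1]\le\varrho^n\int_UF[u_2]$. This is a contradiction. Thus $u_1\le u_2$, and by symmetry $u_1=u_2$. ∎
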